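\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}

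\title[Non-escape of mass from any infinite set of primes]{Non-escape of mass on congruence hyperbolic manifolds from any infinite set of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We rule out escape of mass for Laplace eigenfunctions on congruence quotients of hyperbolic $n$-space, $n\ge3$, assuming only that they are Hecke eigenfunctions at some infinite set of primes, however sparse. With $r$ primes, at most $O(1/r)$ of the mass escapes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS94} predicts that, in negative curvature, the $L^2$-mass of a Laplace eigenfunction equidistributes as the eigenvalue grows. If the manifold has cusps, part of the problem is to show that no mass disappears into them.

For eigenfunctions of the Laplacian and all Hecke operators on the modular surface, Lindenstrauss \cite{Lin06} determined the limit measures up to a scalar, and Soundararajan \cite{Sou10} showed that the scalar is $1$. Soundararajan's method was carried over to quotients of $\HH^3$ by Zaman \cite{Zam12}, and to $\mathrm{SV}_2(\Z)\bs\HH^4$ by de Faveri and Shem-Tov \cite{FS24}. The last result is an ingredient in the proof of QUE for Pitale lifts \cite{FS26}. These arguments need the Hecke operators at a dense set of primes. For escape of mass on surfaces without arithmetic assumptions, see \cite{CLT26}.

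On compact congruence surfaces much less is needed: Brooks and Lindenstrauss \cite{BL14} proved QUE using a single prime. They asked whether a single prime also prevents escape of mass. We show that every infinite set of primes does, in every dimension $n\geq 3$, and that a large finite set prevents all but a small loss.

\subsection{Statement of results}

Let $V$ be an isotropic quadratic space over $\Q$ of signature $(n,1)$, where $n\ge3$. Put $G=\SO(V)$, let $G(\R)^+$ be the identity component of $G(\R)$, and let $G(\Q)^+=G(\Q)\cap G(\R)^+$. For a compact open subgroup $K_f\subset G(\A_f)$, the space
\[
X=G(\Q)^+\bs\big(\HH^n\times G(\A_f)/K_f\big)
\]
is a finite union of non-compact congruence quotients of $\HH^n$. Call an odd prime $p$ \emph{good} if $K_f$ has as a direct factor the stabilizer $K_p\subset G(\Q_p)$ of a unimodular lattice. All but finitely many primes are good. For such $p$ the Hecke algebra $\cH_p=C_c(K_p\bs G(\Q_p)/K_p)$ acts on $L^2(X)$.

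\begin{theorem}\label{thm:main}
There is a constant $C=C(X)$ with the following property. Let $\cP$ be a non-empty set of good primes. Let $\phi_j\in L^2(X)$ be Laplace eigenfunctions of norm $1$, with eigenvalues tending to infinity, which are eigenfunctions of $\cH_p$ for each $p\in\cP$. Then every weak-* limit $\mu$ of the measures $|\phi_j|^2\,d\vol$ satisfies
\[
\mu(X)\ge 1-\frac{C}{|\cP|}.
\]
In particular, if $\cP$ is infinite then $\mu$ is a probability measure.
\end{theorem}

The space $\mathrm{SV}_2(\Z)\bs\HH^4$ is the case in which $G=\mathrm{PGSV}_2$ and $K_f$ is the image of $\mathrm{GSV}_2(\widehat\Z)$. Taking $\cP$ to be the set of all odd primes then recovers \cite[Theorem 1]{FS24}. We assume no bound towards the Ramanujan conjecture. Note also that $\phi_j$ may be a combination of arbitrarily many eigenfunctions of the full Hecke algebra.

Theorem \ref{thm:main} follows from a uniform estimate. Let $X_T$ be the part of $X$ above height $T$ in the cusps (see Section \ref{sec:cusps}), and write $d=n-1$.

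\begin{theorem}\label{thm:uniform}
There is a constant $C=C(X)$ with the following property. Let $\cP$ be a set of $r\geq 1$ good primes. Let $\phi\in L^2(X)$ be a Laplace eigenfunction of norm $1$ and eigenvalue at least $d^2/4+1$, which is an eigenfunction of $\cH_p$ for each $p\in\cP$. Then
\[
\int_{X_T}|\phi|^2\,d\vol\le\frac Cr\qquad\text{for all } T\ge(2^r\max\cP)^C.
\]
\end{theorem}

We do not know whether a finite set of primes can give $\mu(X)=1$, so the question of \cite{BL14} is not settled here. Nor do we improve the rate of decay in $T$ which \cite{FS24} obtains when all primes are available.

\subsection{Sketch of the argument}

This subsection is heuristic and is not used in the proofs.

\subsubsection{What is lost when the primes are sparse}

Let $t$ be the spectral parameter of $\phi$, and let $A(\beta)$ be its Fourier coefficients. A frequency with $|\beta|=te^{-h}$ describes a wave which climbs to height $e^h$ and comes back. It stays in the cusp for time about $h$, and places mass about $h|A(\beta)|^2$ there. In \cite{Sou10, FS24} the Hecke relations force $\sum_{|\beta|\le x}|A(\beta)|^2$ to grow like a power of $x$, so that small frequencies are negligible. With $r$ primes one can only expect growth like a power of $\log x$, which is compatible with all the mass escaping.

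\subsubsection{The proof for sparse sets of primes}

We use the Hecke operators to obtain divisibility. We show that, for each $p\in\cP$, the coefficients at scale $h$ are controlled by those for which $|\beta|^2$ is divisible by a power of $p$ of size $e^{ch}$. Thus the $\cP$-part of $|\beta|^2$ is typically as large as $e^{crh}$.

Frequencies whose norms share a large divisor lie locally in hyperplanes, so a wave built from them cannot concentrate near the rational points of a horosphere. After leaving the cusp, such a wave is unlikely to make another high excursion for time about $rh$. The mass it places in the rest of $X$ is therefore about $r$ times its mass in the cusp. To make this precise we use a test vector in the principal series, in the spirit of \cite{BR99, SV07}, and a simple form of the determinant method \cite{BP89, HB02}.

The obstacle to proving divisibility is that the stabilizer of $\beta$ grows with $n$. The representation of $G(\Q_p)$ on Fourier coefficients can then be far from tempered, so Hecke operators may have norm much larger than their eigenvalue on $\phi$. We show that the part of the spectrum responsible for this lies on boundedly many hypersurfaces, and use an operator which vanishes on them. We combine it with an operator which moves all mass away from small $p$-adic valuations. The use of long propagation at one prime is inspired by \cite{BL14}. Hecke operators tailored to a non-tempered subgroup appear, with a different construction, in \cite{FS26}.

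\section{Preliminaries}

Unless stated otherwise, implied constants depend only on $V$, $K_f$, and the choices made in Sections \ref{sec:group} and \ref{sec:cusps}. We write $e(x)=e^{2\pi ix}$.

\subsection{The group $G$ and the upper half-space}\label{sec:group}

Denote the bilinear form on $V$ by $v\cdot w$. Fix rational isotropic vectors $\be,\be'$ with $\be\cdot\be'=1$. Their orthogonal complement $V_0$ is positive definite of dimension $d$, and we identify $V_0(\R)$ with Euclidean space $\R^d$. Let $M=\SO(V_0)$. Let $\sa(y)$ multiply $\be,\be'$ by $y,y^{-1}$ and fix $V_0$. Let $N$ be the group of transformations
\[
\sn(b)v=v+(v\cdot\be)b-(v\cdot b)\be-\tfrac12(b\cdot b)(v\cdot\be)\be\qquad(b\in V_0).
\]
We realize $\HH^n$ as $\R^d\times\R_{>0}$ in such a way that $\sn(b)$, $\sa(y)$, and $M$ act by translation, dilation, and rotation. The stabilizer of $\infty$ in $G(\Q)^+$ is $P^+=\sa(\Q_{>0})M(\Q)N(\Q)$.

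\subsection{The cusps of $X$}\label{sec:cusps}

The cusps correspond to the finite set $P^+\bs G(\A_f)/K_f$. Fix a $K_f$-stable lattice $\cL\subset V$, and choose representatives $g_i$ such that $\be$ is primitive in $g_i\cL$. Put $\Gamma_i=G(\Q)^+\cap g_iK_fg_i^{-1}$. The stabilizer $\Gamma_{i,\infty}$ of $\infty$ consists of Euclidean isometries, and its translations form a lattice $\Lambda_i\subset V_0(\Q)$ of finite index in $\Gamma_{i,\infty}$.

Rescaling $\cL$ rescales all heights. We may therefore assume that the quotients by $\Gamma_{i,\infty}$ of the horoballs $\{y>1\}\times\{g_i\}$ embed disjointly in $X$. For $T\ge1$, let $X_T$ be the union of the images of $\{y>T\}\times\{g_i\}$. Finally, fix a positive integer $N_0$ such that $N_0\,\beta\cdot\beta'\in\Z$ whenever $\beta,\beta'$ lie in the same dual lattice $\Lambda_i^*$, and set $Q(\beta)=N_0|\beta|^2$.

\subsection{Maass forms and their Fourier coefficients}

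From now on $\phi\in L^2(X)$ has norm $1$ and Laplace eigenvalue $d^2/4+t^2$, with $t\ge1$. It is cuspidal, because a non-zero combination of $y^{d/2\pm it}$ is not square-integrable in a cusp. We normalize its Fourier expansion as
\begin{equation}\label{eq:fourier}
\phi(x,y;g)=(te^{\pi t})^{1/2}\sum_{0\ne\beta\in V_0(\Q)}A(\beta,g)\,y^{d/2}K_{it}(2\pi|\beta|y)\,e(\beta\cdot x).
\end{equation}
Let $\psi=\prod_p\psi_p$ be the character of $\A_f$ which agrees with $e(-x)$ on $\Q$. Invariance under $P^+$ and the density of $\Q$ in $\A_f$ give
\begin{equation}\label{eq:transform}
A(\beta,\sn(b)g)=\psi(\beta\cdot b)A(\beta,g),\qquad a^{d/2}A(\beta,\sa(a)ug)=A(au^{-1}\beta,g)
\end{equation}
for $b\in V_0(\A_f)$, $a\in\Q_{>0}$, and $u\in M(\Q)$. In particular $A(\beta,g_i)=0$ unless $\beta\in\Lambda_i^*$. Put
\[
B(m)=\sum_i\sum_{Q(\beta)=m}|A(\beta,g_i)|^2\qquad\text{and}\qquad Z=N_0t^2.
\]
Thus $B$ is supported on the positive integers, and $Z/m=(t/|\beta|)^2$ if $Q(\beta)=m$.

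\begin{lemma}\label{lem:cusp}
There is $c>0$ such that for $T\ge2$,
\[
\int_{X_T}|\phi|^2\,d\vol\ll e^{-cT}+\sum_{m\le Z/T^2}B(m)\log(Z/m).
\]
\end{lemma}

\begin{proof}
By Parseval's identity,
\begin{equation}\label{eq:parseval}
\int_{X_T}|\phi|^2\,d\vol\asymp te^{\pi t}\sum_mB(m)\int_{2\pi Tt\sqrt{m/Z}}^\infty K_{it}(u)^2\,\frac{du}u.
\end{equation}
Let $E(u)=u^2K_{it}'(u)^2+(t^2-u^2)K_{it}(u)^2$. Bessel's equation gives $E'=-2uK_{it}^2$. The asymptotics of $K_{it}$ give $E(\infty)=0$ and $E(0^+)=\pi t/\sinh\pi t$. Hence $0\le E\ll te^{-\pi t}$, and
\[
K_{it}(u)^2\ll\frac{e^{-\pi t}}t\quad(u\le t/2),\qquad\int_{t/2}^\infty K_{it}(u)^2\,\frac{du}u\le\frac{2E(0^+)}{t^2}\ll\frac{e^{-\pi t}}t.
\]
This handles the terms $m\le Z/T^2$ in \eqref{eq:parseval}.

For $u\ge2t$ the function $K_{it}$ is positive and decreasing, and $E\ge0$ gives $K_{it}'\le-K_{it}/2$. So $K_{it}(u)^2\le e^{-u/2}K_{it}(u/2)^2$ for $u\ge4t$. In the terms $m>Z/T^2$ we have $u\ge2\pi t$ and $u\gg T$. By \eqref{eq:parseval} at height $T/2$, they contribute $O(e^{-cT})$.
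\end{proof}

\section{The sieve inequality and the comparison inequality}

\subsection{Statement of results}

The first of our two technical results involves no Hecke operators. For a finite set of primes $\cP$, write $m_\cP=\prod_{p\in\cP}p^{v_p(m)}$. Set $\kappa=4(2d+3)$.

\begin{theorem}\label{thm:sieve}
There is a constant $D_0$ such that for every set $\cP$ of $r$ primes and every $D\ge\max(4^r,D_0)$,
\[
\sum_{\substack{m\le Z/D^8\\ m_\cP\ge D^{4\kappa}}}B(m)\min\big(\log m_\cP,\,(Z/m)^{1/8}\big)\ll1.
\]
\end{theorem}

The second concerns one prime at a time. What matters is that its constant is independent of $p$, of $J$, and of the Hecke eigenvalues.

\begin{theorem}\label{thm:comparison}
There are constants $p_0$ and $C_0$ such that the following holds. Suppose that $p\ge p_0$ and that $\phi$ is an eigenfunction of $\cH_p$. Then for all positive integers $J$ and $m$ with $p^2\nmid m$,
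\[
\sum_{0\le j\le J}B(mp^{2j})\le C_0\sum_{J<j\le C_0J}B(mp^{2j}).
\]
\end{theorem}

\subsection{Theorems \ref{thm:sieve} and \ref{thm:comparison} imply Theorems \ref{thm:main} and \ref{thm:uniform}}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
The claim is trivial for $r\le2p_0$ if $C\ge2p_0$. Otherwise we discard the primes below $p_0$, which at most halves $r$. So assume that all $p\in\cP$ satisfy $p\ge p_0$.

Let $h$ run over the numbers $2^l\log T$ with $l\ge0$, and put $F(h)=\sum_{m\le Ze^{-h}}B(m)$. By Lemma \ref{lem:cusp} it is enough to prove that $\sum_hhF(h)\ll1/r$.

Given $p\in\cP$, let $J=\lfloor h/(4C_0\log p)\rfloor$, which is at least $1$ if $C$ is large. In $F(h)$, keep the terms with $v_p(m)\ge2J+2$ and apply Theorem \ref{thm:comparison} to the others. Since $p^{2C_0J}\le e^{h/2}$ and $p^{2J+2}\ge e^{h/(2C_0)}$, we obtain
\[
F(h)\ll\sum_{\substack{m\le Ze^{-h/2}\\ v_p(m)\log p\ge h/(2C_0)}}B(m).
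\]
Multiply by $h$ and sum over $h$ and $p$. For fixed $m$ and $p$, the sum over $h$ is geometric and is $\ll\min(\log(Z/m),v_p(m)\log p)$. Therefore
\[
r\sum_hhF(h)\ll\sum_{\substack{m\le Z/\sqrt T\\ m_\cP\ge T^{1/(2C_0)}}}B(m)\min\big(r\log(Z/m),\,\log m_\cP\big).
\]
Let $D=\max(4^r,D_0)$. If $C$ is large then $\sqrt T\ge D^8$ and $T^{1/(2C_0)}\ge D^{4\kappa}$. In the last sum we then have $r\le\log(Z/m)$, so $r\log(Z/m)\ll(Z/m)^{1/8}$. By Theorem \ref{thm:sieve} the sum is $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:uniform} to any $r$ elements of $\cP$, with a fixed admissible $T$. As $X\setminus X_T$ is compact, $\mu(X\setminus X_T)\ge1-C/r$. Take $r=|\cP|$ if $\cP$ is finite, and let $r\to\infty$ otherwise.
\end{proof}

\section{Two lemmas on frequencies of divisible norm}

In this section and the next we fix one cusp. We drop its index from $\Gamma_i$ and $\Lambda_i$, and write $A(\beta)=A(\beta,g_i)$. For a positive integer $\ell$, let
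\[
\Lambda^*(\ell)=\{\beta\in\Lambda^*:\ell\mid Q(\beta)\}.
\]
In both lemmas below, $Y$ exceeds a suitable constant and $\ell\ge Y^{2d+3}$.

\begin{lemma}\label{lem:hyperplane}
The points of $\Lambda^*(\ell)$ in any cube of side $Y$ lie in an affine hyperplane.
\end{lemma}

\begin{proof}
Suppose that $\beta_0,\dots,\beta_d$ are affinely independent points of this kind, and let $\mathbf D=(Q(\beta_a-\beta_b))_{a,b}$. The integer matrix $(2N_0\,\beta_a\cdot\beta_b)_{a,b}$ has rank at most $d$ and is congruent to $-\mathbf D$ modulo $\ell$. Thus $\ell\mid\det\mathbf D$. Since $\det\mathbf D\ll Y^{2d+2}$, the determinant is zero.

On the other hand, the quadratic form of $\mathbf D$ is positive at $(1,\dots,1)$. On the hyperplane $\sum c_a=0$ it equals $-2N_0|\sum c_a\beta_a|^2$, which is negative definite. So $\mathbf D$ has signature $(1,d)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:balls}
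Let $f$ be a trigonometric polynomial with frequencies in $\Lambda^*(\ell)$. Let $\cZ\subset\R^d$ be $\Lambda$-periodic and $R$-separated, and let $1/Y\le\rho\le R$. Then
\[
\int_{\R^d/\Lambda}|f(x)|^2\,\#\{\zeta\in\cZ:|x-\zeta|\le\rho\}\,dx\ll\frac\rho R\int_{\R^d/\Lambda}|f(x)|^2\,dx.
\]
\end{lemma}

\begin{proof}
Fix a Schwartz function $\eta\ge0$ which is at least $1$ on the unit ball and whose Fourier transform is supported in the unit ball. The counting function is at most $\Xi(x)=\sum_\zeta\eta((x-\zeta)/\rho)$, all of whose frequencies have length at most $Y$.

Tile frequency space by cubes $\square$ of side $Y$, and write $f=\sum f_\square$ accordingly. Each $f_\square$ is orthogonal with respect to $\Xi\,dx$ to all but $O(1)$ of the others, so $\int|f|^2\Xi\ll\sum_\square\int|f_\square|^2\Xi$. By Lemma \ref{lem:hyperplane}, $|f_\square|$ is constant in the direction of some unit vector $v$. In $\int|f_\square|^2\Xi$ we may therefore replace $\Xi(x)$ by
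\[
\frac1R\int_0^R\Xi(x+sv)\,ds\ll\frac\rho R\sum_{\zeta\in\cZ}\Big(1+\frac{|x-\zeta|}R\Big)^{-d-1}\ll\frac\rho R.
\]
Summing over the cubes finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:sieve}}

\subsection{A lift to the unit tangent bundle}

The group $G(\R)^+$ acts conformally on $\R^d\cup\{\infty\}$, and we write $|g'(x)|$ for the conformal factor. Let $\bar\sn(u)$ be the conjugate of $\sn(u)$ by the inversion $x\mapsto x/|x|^2$, so that
\begin{equation}\label{eq:nbar}
\bar\sn(u)x=\frac{x+|x|^2u}{1+2u\cdot x+|u|^2|x|^2},\qquad|\bar\sn(u)'(x)|=\frac1{1+2u\cdot x+|u|^2|x|^2}.
\end{equation}
We use the coordinates $g=\sn(x)\sa(y)\bar\sn(u)$ on $G(\R)^+/M(\R)$, which cover the set where $g0\ne\infty$. The invariant measure is $y^{-d-1}dx\,dy\,du$, and
\begin{equation}\label{eq:endpoints}
g0=x,\qquad|g'(0)|=y,\qquad g\infty=x+yu/|u|^2.
\end{equation}

\begin{lemma}\label{lem:lift}
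There are $c_0=c_0(d)>0$ and a smooth function $\Phi$ on $\Gamma\bs G(\R)^+/M(\R)$ with $\|\Phi\|_2\ll1$ such that the Fourier coefficients $\Phi_\beta(y,u)$ of $\Phi$ in the variable $x$ satisfy
\[
|\Phi_\beta(y,u)|^2\gg t^{d/2}y^d|A(\beta)|^2\qquad\text{if }\beta\neq0,\quad |u|\le c_0,\quad|u+\pi y\beta/t|\le t^{-1/2}.
\]
\end{lemma}

\begin{proof}
Consider the unitary spherical principal series on $L^2(\R^d)$, given by
\[
\pi_t(g)v(x)=|(g^{-1})'(x)|^{d/2+it}\,v(g^{-1}x),
\]
with spherical vector $v_0(x)=(1+|x|^2)^{-d/2-it}$. The matrix coefficient of $\phi(\,\cdot\,;g_i)$ is a multiple of that of $v_0$. Hence there is an intertwining map $v\mapsto\Phi^v$ into $L^2(\Gamma\bs G(\R)^+)$, of norm $O(1)$, with $\Phi^{v_0}=\phi(\,\cdot\,;g_i)$.

For a smooth vector $v$ and $\xi\ne0$, put $\hat v(\xi)=\int v(x)e(\xi\cdot x)\,dx$, defined by integration by parts. We claim that the $\beta$-th Fourier coefficient of $x\mapsto\Phi^v(\sn(x))$ equals $a(\beta)\hat v(\beta)$ for a scalar $a(\beta)$. Both functionals transform under $\sn(x)$ by $e(\beta\cdot x)$, so for a suitable $a(\beta)$ they agree on $C_c^\infty(\R^d)$. Their difference is a distribution supported at $\infty$. Translations act unipotently on such distributions, so the difference is zero.

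We have $|\hat v_0(\xi)|=2\pi^{d/2}|K_{it}(2\pi|\xi|)|/|\Gamma(d/2+it)|$. Comparing with \eqref{eq:fourier} and using Stirling's formula gives $|a(\beta)|^2\asymp t^d|A(\beta)|^2$.

Now fix a non-zero smooth radial function $\eta\ge0$ supported in $|x|\le1/2$. Take $v(x)=t^{d/4}\eta(\sqrt t\,x)$ and $\Phi=\Phi^v$. Then
\[
\Phi_\beta(y,u)=a(\beta)\,y^{d/2-it}\int v(x)\,|\bar\sn(u)'(x)|^{d/2-it}\,e\big(y\beta\cdot\bar\sn(u)x\big)\,dx.
\]
The hypotheses imply $y|\beta|\le t$, and $|x|^2\le1/t$ on the support of $v$. By \eqref{eq:nbar} the integrand is
\[
v(x)\exp\big(2it\,(u+\pi y\beta/t)\cdot x\big)\big(1+O(|u|)\big).
\]
The phase has absolute value at most $1$. If $c_0$ is small, the real part of the integral is therefore $\gg t^{-d/4}$, as required.
\end{proof}

\subsection{Counting returns to the cusp}

Let $D\ge\max(4^r,D_0)$, with $D_0$ sufficiently large. In the rest of this section $i$ and $j$ denote positive integers with $2^i,2^j\ge\log D$. Put
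\[
L_j=2^j,\qquad\eps_j=\frac1{DL_j^2},\qquad\Omega_j=\big\{\sn(x)\sa(y)\bar\sn(u):e^{-2L_j}<y\le e^{-L_j},\ |u|\le\eps_jy\big\}.
\]
Note that $e^{-2L_j}\le\eps_j\le\min(c_0,1/4)$. By \eqref{eq:endpoints}, the condition on $u$ says that $|g0-g\infty|\ge1/\eps_j$. The sets $\Omega_j\subset G(\R)^+/M(\R)$ are disjoint and $\Gamma_\infty$-invariant. Let
\[
\cM_j(g)=\#\{\gamma\in\Gamma_\infty\bs\Gamma:\gamma g\in\Omega_j\},
\]
and let $\cM_j'(g)$ be the same count without the identity coset.

\begin{lemma}\label{lem:returns}
Let $j\le i$, and let $y$ and $u\ne0$ satisfy the conditions defining $\Omega_i$. If $f$ is a trigonometric polynomial with frequencies in $\Lambda^*(\ell)$, where $\ell\ge e^{\kappa L_i}$, then
\[
\int_{\R^d/\Lambda}|f(x)|^2\,\cM_j'\big(\sn(x)\sa(y)\bar\sn(u)\big)\,dx\ll\eps_jL_j\int_{\R^d/\Lambda}|f(x)|^2\,dx.
\]
\end{lemma}

\begin{proof}
A non-identity coset $\Gamma_\infty\gamma$ is determined by $\zeta=\gamma^{-1}\infty\in\R^d$. There is $\varrho=\varrho_\zeta>0$ such that
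\[
|\gamma'(x)|=\frac\varrho{|x-\zeta|^2},\qquad|\gamma x-\gamma x'|=\frac{\varrho\,|x-x'|}{|x-\zeta|\,|x'-\zeta|}.
\]
The horoball $\gamma^{-1}\{y>1\}$ has Euclidean diameter $\varrho$. These horoballs are disjoint from each other and from $\{y>1\}$, so $\varrho_\zeta\le1$ and $|\zeta-\zeta'|^2\ge\varrho_\zeta\varrho_{\zeta'}$ for $\zeta\neq\zeta'$. Hence for $R=1,\frac12,\frac14,\dots$ the $\Lambda$-periodic set $\cZ_R=\{\zeta:R/2<\varrho_\zeta\le R\}$ is $R/2$-separated.

Let $g=\sn(x)\sa(y)\bar\sn(u)$ and $x'=x+yu/|u|^2$. If $\gamma g\in\Omega_j$ then
\begin{equation}\label{eq:return}
e^{-2L_j}<\frac{y\varrho}{|x-\zeta|^2}\le1,
\end{equation}
and $|\gamma x-\gamma x'|\ge1/\eps_j$. By the triangle inequality, the latter condition puts $x$ or $x'$ within $2\eps_j\varrho$ of $\zeta$. We treat these two cases using Lemma \ref{lem:balls} with $Y=e^{4L_i}$.

Suppose that $|x-\zeta|\le2\eps_j\varrho$, with $\zeta\in\cZ_R$. Then \eqref{eq:return} gives $R\ge y$ and
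\[
|x-\zeta|\le\rho_R:=\min\big(2\eps_jR,\ e^{L_j}\sqrt{yR}\big).
\]
Here $1/Y\le\rho_R\le R/2$. So the contribution of this case, divided by $\int|f|^2$, is
\[
\ll\sum_{R\ge y}\min\big(\eps_j,\ e^{L_j}\sqrt{y/R}\big)\ll\eps_jL_j.
\]
Indeed, there are $O(L_j)$ terms with $R\le ye^{2L_j}\eps_j^{-2}$, and the rest form a geometric series with sum $O(\eps_j)$.

Suppose instead that $|x'-\zeta|\le2\eps_j\varrho$. Since $|x-x'|\ge1/\eps_i\ge4$, we have $|x-\zeta|\ge1$, and \eqref{eq:return} gives $R\ge e^{-2L_j}$. This leaves $O(L_j)$ values of $R$. For each of them, apply Lemma \ref{lem:balls} to $\cZ_R-yu/|u|^2$ with radius $2\eps_jR\ge1/Y$. The total is again $O(\eps_jL_j)$.
\end{proof}

\subsection{A Poincar\'e series}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
We may treat each cusp separately. Let $\mathcal B_i$ be the set of non-zero $\beta\in\Lambda^*$ for which $m=Q(\beta)$ satisfies $m\le Z/D^8$, $m_\cP\ge D^{4\kappa}$, and
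\[
L_i\le\min\Big(\frac{\log m_\cP}{2\kappa},\ (Z/m)^{1/8}\Big)<2L_i.
\]
The minimum is at least $2\log D$, so our indices $i$ cover all the terms in the theorem. We must show that $\sum_iL_i\sum_{\beta\in\mathcal B_i}|A(\beta)|^2\ll1$. Define
\[
\Psi_i=\one_{\Omega_i}\sum_{\beta\in\mathcal B_i}\Phi_\beta(y,u)\,e(\beta\cdot x),\qquad\Psi=\sum_i\Psi_i.
\]
These are bounded, compactly supported functions on $\Lambda\bs G(\R)^+$.

If $\beta\in\mathcal B_i$ then $t/|\beta|=(Z/m)^{1/2}\ge D^2L_i^2=D/\eps_i$. Also $N_0t^2\ge D^8m\ge N_0e^{2\kappa L_i}$. For $e^{-2L_i}<y\le e^{-L_i}$, both $\pi y|\beta|/t$ and $t^{-1/2}$ are therefore at most $\eps_iy/2$. Thus the ball $|u+\pi y\beta/t|\le t^{-1/2}$ lies in $|u|\le\eps_iy$, and Lemma \ref{lem:lift} gives
\begin{equation}\label{eq:lower}
\|\Psi\|^2=\sum_i\|\Psi_i\|^2\gg\sum_iL_i\sum_{\beta\in\mathcal B_i}|A(\beta)|^2.
\end{equation}

Let $\Theta_i(g)=\sum_{\gamma\in\Lambda\bs\Gamma}\Psi_i(\gamma g)$ and $\Theta=\sum_i\Theta_i$. Orthogonality in $x$ and unfolding give
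\[
\|\Psi\|^2=\int_{\Lambda\bs G(\R)^+}\Phi\overline\Psi=\int_{\Gamma\bs G(\R)^+}\Phi\overline\Theta\ll\|\Theta\|.
\]
In view of \eqref{eq:lower}, it remains to prove that $\|\Theta\|\ll\|\Psi\|$.

First we show that $\mathcal B_i$ is covered by at most $4^r$ sets $\Lambda^*(\ell)$ with $\ell\ge e^{\kappa L_i}$. For $\beta\in\mathcal B_i$, the integers $k_p=\lfloor r\,v_p(Q(\beta))\log p/(\kappa L_i)\rfloor$, $p\in\cP$, have sum at least $r$. Decrease them, keeping them non-negative, until the sum is $r$. Then
\[
\ell=\prod_{p\in\cP}p^{\lceil k_p\kappa L_i/(r\log p)\rceil}
\]
divides $Q(\beta)$ and is at least $e^{\kappa L_i}$. There are $\binom{2r-1}r\le4^r$ possible tuples $(k_p)$. Partition $\mathcal B_i$ accordingly. By Cauchy--Schwarz and Lemma \ref{lem:returns},
\begin{equation}\label{eq:offdiag}
\int|\Psi_i|^2\cM_j'\ll4^r\eps_jL_j\|\Psi_i\|^2\le2^{-j}\|\Psi_i\|^2\qquad(j\le i).
\end{equation}

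Let $\mathcal R_i(g)=\#\{j\le i:\cM_j(g)>0\}$, which is $\Gamma$-invariant. As $i$ runs over the indices with $\Theta_i(g)\ne0$, the numbers $\mathcal R_i(g)$ are distinct positive integers. Applying Cauchy--Schwarz twice,
\[
|\Theta(g)|^2\le2\sum_i\mathcal R_i(g)^2|\Theta_i(g)|^2\ll\sum_i\mathcal R_i(g)^2\cM_i(g)\sum_{\gamma\in\Lambda\bs\Gamma}|\Psi_i(\gamma g)|^2.
\]
On $\Omega_i$ we have $\cM_i=1+\cM_i'$, and $\cM_j=\cM_j'$ for $j<i$. It follows that on $\Omega_i$,
\[
\mathcal R_i^2\cM_i\le1+4\sum_{j\le i}j^2\cM_j'.
\]
Indeed, the left side is $1$ if all these $\cM_j'$ vanish. Otherwise let $j\le i$ be the largest index with $\cM_j'>0$. If $j<i$ then $\cM_i=1$ and $\mathcal R_i\le2j$, while if $j=i$ then $\cM_i\le2\cM_i'$ and $\mathcal R_i\le i$. Unfolding and using \eqref{eq:offdiag}, we conclude that
\[
\|\Theta\|^2\ll\sum_i\Big(1+\sum_{j\le i}j^22^{-j}\Big)\|\Psi_i\|^2\ll\|\Psi\|^2.\qedhere
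\]
\end{proof}

\section{Proof of Theorem \ref{thm:comparison}: auxiliary results}\label{sec:local}

In this section all groups and vector spaces are taken over $\Q_p$. We take $p_0$ so large that every $p\ge p_0$ is good and prime to $N_0$, the lattice $\cL_p$ is unimodular with stabilizer $K=K_p$, and $\cL_p=\Z_p\be\oplus\cL_0\oplus\Z_p\be'$ with $\cL_0\subset V_0$. Let $\|\cdot\|$ be the norm on $V$ with unit ball $\cL_p$.

\subsection{The Hecke algebra}

Write $\cL_p$ as an orthogonal sum of hyperbolic planes $\Z_pv_i\oplus\Z_pv_{-i}$, $1\le i\le k$, and a lattice in an anisotropic space $V_{\rm an}$. Then $|v\cdot v|_p=\|v\|^2$ on $V_{\rm an}$. For $\lambda\in\Z^k$, let $a_\lambda$ multiply $v_{\pm i}$ by $p^{\pm\lambda_i}$ and fix $V_{\rm an}$.

Call $\lambda\in\R^k$ \emph{dominant} if $\lambda_1\ge\dots\ge\lambda_k\ge\lambda_{k+1}:=0$. Equivalently, $\lambda$ is a non-negative combination of the vectors $\omega_i=(1,\dots,1,0,\dots,0)$ with $i$ ones. The group $G$ is the disjoint union of the sets $C_\lambda=Ka_\lambda K$ over dominant $\lambda\in\Z^k$, with one modification. If $V_{\rm an}=0$, we also include in $C_\lambda$ the double coset obtained by exchanging $v_k$ and $v_{-k}$. Our arguments apply equally to this second basis.

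Let $\cW$ be the group of signed permutations. It acts on Laurent polynomials in $z\in(\C^\times)^k$, and we call the invariant ones \emph{symmetric}. For symmetric $F$, let $\sT(F)\in\cH_p$ be the element with Satake transform $F$. With $\vol(K)=1$, we use three standard facts.

\begin{enumerate}
\item[(H1)] \emph{Macdonald's formula} \cite{Mac71, Cas80}. Let $\alpha$ run over the positive relative coroots. There are $q_\alpha\in\{p,p^2\}$ such that for dominant $\lambda$ the Satake transform of $\one_{C_\lambda}$ is a non-zero multiple of
\[
\sum_{w\in\cW}w\Big(z^\lambda\prod_\alpha\frac{1-q_\alpha^{-1}z^{-\alpha}}{1-z^{-\alpha}}\Big).
\]
We have $\nu\cdot\alpha\ge0$ for dominant $\nu$.

\item[(H2)] \emph{Triangularity and Plancherel} \cite{Mac71}. The function $\sT(F)$ is supported on those $C_\lambda$ for which $\lambda$ lies in the convex hull of the exponents of $F$. Its norm in $L^2(G)$ is at most the maximum of $|F|$ on the torus $|z_1|=\dots=|z_k|=1$.

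\item[(H3)] \emph{Bernstein's elements} \cite{HKP10, Hai09}. Let $I\subset K$ be the Iwahori subgroup of the flag defined by $v_1,\dots,v_k$, and let $e_I$ denote averaging over $I$. For dominant $\lambda$ put $\delta(\lambda)=[Ia_\lambda I:I]$. This is multiplicative in $\lambda$, and $\vol(C_\lambda)\ll\delta(\lambda)$. In any representation $\Pi$ of $G$, the operators $\theta_\lambda=\delta(\lambda)^{1/2}e_I\Pi(a_\lambda)$ on $I$-fixed vectors extend to an action of $\Z^k$. On $K$-fixed vectors, $\sT(F)$ acts as $F(\theta)$.
\end{enumerate}

\subsection{The representation on Fourier coefficients}

Fix $\beta\in V_0$ with $v_p(\beta\cdot\beta)\in\{0,1\}$. Let $V_1$ be its orthogonal complement in $V_0$, and put $S=\SO(V_1)$ and $H=SN$. The group $H$ is unimodular and fixes both $\be$ and $\be\wedge\beta$. Fix an irreducible unitary representation $\tau$ of $S$. Let $\cV$ be the Hilbert space of $\tau$-valued functions on $G$ which satisfy
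\begin{equation}\label{eq:bessel}
f(s\,\sn(b)g)=\psi_p(\beta\cdot b)\,\tau(s)f(g)
\end{equation}
and are square-integrable on $H\bs G$. The group $G$ acts on $\cV$ by right translation, denoted $\Pi$. Let $\cV_c$ be the dense subspace of smooth vectors with compact support modulo $H$. Define a function on $H\bs G/K$ by
\[
\sh(g)=\log_p\|g^{-1}\be\|.
\]

\begin{lemma}\label{lem:vanishing}
Let $J\geq 1$ be an integer, and let $f,f'\in\cV^K$ be supported in $\{\sh\le J\}$. If $\lambda$ is dominant and $\lambda_k\ge2J+4$, then $\langle\Pi(g)f,f'\rangle=0$ for all $g\in C_\lambda$.
\end{lemma}

\begin{proof}
We first show that every $\varphi\in\cV^I$ vanishes on $E=\{\sh\le-2\}$. Write $g\in N\sa(y)uK$ with $u\in M$, so that $\sh(g)=v_p(y)$. For $b\in py\,u\cL_0$, the element $g^{-1}\sn(b)g$ lies in $K$ and is trivial modulo $p$, so it lies in $I$. If $\varphi(g)\ne0$, then $\psi_p(\beta\cdot b)=1$ for all such $b$, which means that $py\,u^{-1}\beta\in\cL_0$. Hence $2+2\sh(g)+v_p(\beta\cdot\beta)\ge0$, and $g\notin E$.

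Now let $\lambda'=(J+2)\omega_k$ and $\lambda''=\lambda-\lambda'$. Put $\varphi=\Pi(a_{\lambda'})f$ and $\varphi'=\Pi(a_{\lambda''})^{-1}f'$, so that $\langle\Pi(a_\lambda)f,f'\rangle=\langle\varphi,\varphi'\rangle$. Suppose that $g$ lies in the support of both $\varphi$ and $\varphi'$, and let $v=g^{-1}\be$. Then $\|a_{\lambda'}^{-1}v\|\le p^J$ and $\|a_{\lambda''}v\|\le p^J$. So the coordinates of $v$ along all the $v_{\pm i}$ are divisible by $p^2$. Since $v$ is isotropic, so is its component in $V_{\rm an}$. Thus $g\in E$.

We have the Iwahori factorization $I=I^+I^0I^-$. Here $I^0$ commutes with the $a_\lambda$, and for dominant $\lambda$, conjugation by $a_\lambda$ maps $I^+$ into itself and conjugation by $a_\lambda^{-1}$ maps $I^-$ into itself. So $\varphi'$ is fixed by $I^+$ and $\one_E\varphi$ is fixed by $I^0I^-$. Therefore
\[
\langle\varphi,\varphi'\rangle=\langle\one_E\varphi,\varphi'\rangle=\langle e_I(\one_E\varphi),\varphi'\rangle.
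\]
The vector $e_I(\one_E\varphi)$ is $I$-fixed and supported in $E$, so it is zero.
\end{proof}

Although $\cV$ is not admissible, the next lemma shows that its matrix coefficients have only boundedly many exponents.

\begin{lemma}\label{lem:exponents}
For $1\le i\le k$ there is a monic polynomial $R_i$, of degree bounded in terms of $n$, with the following property. For all $f,f'\in\cV_c^I$ there is $m_0$ such that
\[
\langle\theta_\lambda R_i(\theta_{\omega_i})f,f'\rangle=0
\]
for every dominant $\lambda$ with $\lambda_i-\lambda_{i+1}\ge m_0$. If $V_{\rm an}=0$, the same polynomials work for both bases.
\end{lemma}

\begin{proof}
Let $W$ and $W^-$ be the spans of $v_1,\dots,v_i$ and of $v_{-1},\dots,v_{-i}$, and let $V'$ be the orthogonal complement of $W\oplus W^-$. Let $P_W$ be the stabilizer of $W$ and $U$ its unipotent radical. Call $\varphi\in\cV_c$ \emph{negligible} if for each $f'\in\cV_c$ we have $\langle\Pi(a_\lambda)\varphi,f'\rangle=0$ for all dominant $\lambda$ with $\lambda_i-\lambda_{i+1}$ sufficiently large. Vectors of the form $\Pi(u)\varphi-\varphi$ with $u\in U$ are negligible, because $a_\lambda ua_\lambda^{-1}\to1$. Put
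\[
\cY_1=\{g:\be\in gW\},\qquad\cY_2=\{g:\be\notin gW,\ \be\perp gW,\ \beta\perp gW\}.
\]
These sets are invariant under $H$ on the left and $P_W$ on the right. Both $\cY_1$ and $\cY=\cY_1\cup\cY_2$ are closed.

\emph{Step 1: if $\varphi$ vanishes on $\cY$ then it is negligible.} Otherwise there is a sequence of dominant $\lambda$ with $\lambda_i-\lambda_{i+1}\to\infty$, and of points $g_\lambda$ in the support of $\varphi$, such that $g_\lambda a_\lambda^{-1}$ lies in the support of $f'$. After translating by $H$ and passing to a subsequence, $g_\lambda$ converges to a point $g$ in the support of $\varphi$. The vectors $a_\lambda g_\lambda^{-1}\be$ and $a_\lambda g_\lambda^{-1}(\be\wedge\beta)$ stay bounded. But $a_\lambda$ expands both $W^-$ and $V'\wedge W^-$ by a factor of at least $p^{\lambda_i-\lambda_{i+1}}$. Writing $v=g^{-1}\be$ and $b=g^{-1}\beta$, we deduce that $v_{W^-}=0$ and $v_{V'}\wedge b_{W^-}=0$. Hence either $v\in W$ or $v,b\perp W$. So $g\in\cY$, a contradiction.

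Let $\cV_c(\cY)$, $\cV_c(\cY_1)$, $\cV_c(\cY_2)$ be the spaces of locally constant functions on these sets which satisfy \eqref{eq:bessel} and have compact support modulo $H$. Restriction maps $\cV_c$ onto $\cV_c(\cY)$, which is an extension of $\cV_c(\cY_1)$ by $\cV_c(\cY_2)$. We study their $U$-coinvariants, recalling that taking coinvariants is exact.

\emph{Step 2: $\cV_c(\cY_1)_U=0$.} For $g\in\cY_1$ we have $(gW)^\perp=\Q_p\be\oplus(V_0\cap(gW)^\perp)$. The vector $\beta$ is not orthogonal to this space, since otherwise it would lie in the isotropic space $gW$. So there is $b\in V_0\cap(gW)^\perp$ with $\beta\cdot b=1/p$. The element $\sn(b)$ acts trivially on $gW$ and on $(gW)^\perp/gW$, so $u_g=g^{-1}\sn(b)g\in U$.

Let $\varphi\in\cV_c(\cY_1)$ be supported in $H\Omega$, with $\Omega\subset\cY_1$ compact. We can choose $b$ to be bounded for $g\in\Omega$, so that all the $u_g$ lie in a compact open subgroup $U_0\subset U$. The average $\bar\varphi$ of $\varphi$ over $U_0$ satisfies $\bar\varphi(g)=\bar\varphi(gu_g)=\psi_p(1/p)\bar\varphi(g)$ for $g\in\Omega$. It therefore vanishes on $H\Omega U_0$, and hence everywhere.

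\emph{Step 3: a non-zero polynomial in $a_{\omega_i}$ of bounded degree annihilates $\cV_c(\cY_2)_U$.} For $g\in\cY_2$, the space $gW\subset\Q_p\be\oplus V_1$ is a graph over an isotropic $i$-dimensional subspace of $V_1$. The group $N$ permutes the graphs over a given subspace transitively, and $S$ has at most two orbits on such subspaces. So $\cY_2$ is a union of at most two double cosets $Hg_0P_W$, each open and closed in $\cY_2$, with $g_0W\subset V_1$. Since $U$ is transitive on the isotropic subspaces dual to $W$, we may also arrange that $g_0W^-\subset V_1$. Then $s=g_0a_{\omega_i}g_0^{-1}$ lies in $S$, and is central in a Levi subgroup of the stabilizer $P_S$ of $g_0W$ in $S$.

The functions on $Hg_0P_W$ form the representation of $P_W$ compactly induced from the conjugate of $\tau^\infty\otimes\psi_p$ on $H'=P_W\cap g_0^{-1}Hg_0$. By \cite[\S5]{BZ77}, its $U$-coinvariants are compactly induced from $H'U/U$ to $P_W/U$, the inducing representation being the space of $(H'\cap U)$-coinvariants, twisted by a modulus character. This space is a quotient of the Jacquet module of $\tau^\infty$ along $P_S$, because $g_0(H'\cap U)g_0^{-1}$ contains the unipotent radical of $P_S$. The element $a_{\omega_i}$ lies in $H'$ and is central in $P_W/U$. So it acts on the induced representation, up to a positive scalar, through the action of $s$ on that quotient. The Jacquet module of an irreducible representation of $S$ has length bounded in terms of $n$ \cite[\S2]{BZ77}, and $s$ acts by a scalar on each constituent. This proves Step 3.

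By Steps 2 and 3, a non-zero polynomial $R$ of bounded degree in $a_{\omega_i}$ annihilates $\cV_c(\cY)_U$. By Step 1, $R(\Pi(a_{\omega_i}))f$ is then negligible for every $f\in\cV_c$. By (H3) we may take for $R_i(X)$ the monic multiple of $R(\delta(\omega_i)^{-1/2}X)$.

Finally, exchanging $v_{\pm k}$ changes neither $W$ nor $a_{\omega_i}$ if $i<k$. If $i=k$, then $\cY_2$ is empty for both bases, and we take $R_k=1$.
\end{proof}

We now pass from matrix coefficients to the spectrum, following the principle of \cite{CHH88}. For dominant $\sigma\in\R^k$, let
\[
\Sigma(\sigma)=\{z\in(\C^\times)^k:|z^\omega|\le e^{\sigma\cdot\omega_i}\text{ for all }i\text{ and all }\omega\in\cW\omega_i\}.
\]
On this set $|z^{w\lambda}|\le e^{\sigma\cdot\lambda}$ for all dominant $\lambda$ and $w\in\cW$. Factor $R_i=R_i^>R_i^\le$, where $R_i^>$ collects the roots of modulus greater than $e^{\sigma\cdot\omega_i}$.

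\begin{lemma}\label{lem:norm}
Let $F$ be a symmetric Laurent polynomial which is divisible by $R_i^>(z^{\omega_i})$ for each $i$. Then the operator norm of $\sT(F)$ on $\cV^K$ is at most $\sup_{\Sigma(\sigma)}|F|$.
\end{lemma}

\begin{proof}
Let $f\in\cV_c^K$ and $\varphi=\sT(F)f=F(\theta)f$. In this proof, implied constants may depend on all the data. Write dominant $\lambda$ as $\sum m_i\omega_i$. Apply Lemma \ref{lem:exponents} to $\varphi$ and to the vector $F_i(\theta)f$, where $F_i=F/R_i^>(z^{\omega_i})$. It shows that $\langle\theta_\lambda\varphi,\varphi\rangle$, as a function of $m_i\ge m_0$, satisfies the linear recurrence with characteristic polynomial $R_i^\le$, whatever the values of the other variables. Using these recurrences one variable at a time, we find that
\begin{equation}\label{eq:decay}
\vol(C_\lambda)^{1/2}\,|\langle\Pi(g)\varphi,\varphi\rangle|\ll(1+\lambda_1)^{O(1)}e^{\sigma\cdot\lambda}\qquad(g\in C_\lambda).
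\end{equation}

The operators attached to symmetric polynomials form a commutative $*$-algebra. Let $\mu_f$ be the spectral measure of $f$ on $(\C^\times)^k/\cW$. Fix $i$ and put $s_l(z)=\sum_{\omega\in\cW\omega_i}z^{l\omega}$. The operator $\sT(s_l)$ is self-adjoint. By (H2), $\sT(s_l^2)$ is bounded in $L^2(G)$ and supported on $O(l^k)$ sets $C_\lambda$, all with $\lambda_1\le 2l$ and $\sigma\cdot\lambda\le2l\,\sigma\cdot\omega_i$. Cauchy--Schwarz and \eqref{eq:decay} now give
\[
\int|s_l|^2|F|^2\,d\mu_f=\langle\sT(s_l^2)\varphi,\varphi\rangle\ll l^{O(1)}e^{2l\,\sigma\cdot\omega_i}.
\]
Multiply by $e^{-2l(\sigma\cdot\omega_i+\eps)}$, sum over $l$, and let $\eps\to0$. This shows that $\limsup_l|s_l(z)|^{1/l}\le e^{\sigma\cdot\omega_i}$ almost everywhere with respect to $|F|^2\mu_f$. The limit superior equals $\max_{\omega\in\cW\omega_i}|z^\omega|$, as one sees from the poles of $\sum_ls_l(z)X^l$.

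Hence $|F|^2\mu_f$ is carried by $\Sigma(\sigma)$, and $\|\varphi\|\le\|f\|\sup_{\Sigma(\sigma)}|F|$. Since $\cV_c^K$ is dense in $\cV^K$, the lemma follows.
\end{proof}

\section{Concluding the proof of Theorem \ref{thm:comparison}}

The local form of the comparison inequality is as follows. We keep the notation of Section \ref{sec:local}, and enlarge $p_0$ if necessary.

\begin{proposition}\label{prop:local}
There is $C=C(n)$ such that the following holds for $p\ge p_0$. Let $f$ be a right $K$-invariant eigenfunction of $\cH_p$ satisfying \eqref{eq:bessel}, and suppose that $f\one_{\sh\le j}\in\cV$ for all $j$. Then for every integer $J\ge1$,
\[
\|f\one_{\sh\le J}\|\le C\,\|f\one_{J<\sh\le CJ}\|.
\]
\end{proposition}

We first explain why this suffices.

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
We may assume that some $B(mp^{2j})$ is non-zero. Then there is $\beta\in V_0(\Q)$ with $Q(\beta)=m$, and $v_p(\beta\cdot\beta)\in\{0,1\}$. Let $S$ be its stabilizer in $M$, now regarded as a $\Q$-group, and let $H=SN$. As $S(\R)$ is compact, $S(\Q)$ is discrete and cocompact in $S(\A_f)$. For $j\in\Z$, let $E_j$ be the set of $g\in G(\A_f)$ such that $p^j\be$ is primitive in $g\cL$. We claim that
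\begin{equation}\label{eq:adelic}
\int_{S(\Q)N(\A_f)\bs E_j}|A(\beta,g)|^2\,dg\asymp B(mp^{2j}),
\end{equation}
where we use counting measure on $S(\Q)$ and fixed Haar measures on $N(\A_f)$ and $G(\A_f)$.

Indeed, $E_j$ is the union of the double cosets $S(\Q)N(\A_f)gK_f$ with $g=\sa(p^j)ug_i$ and $u\in M(\Q)$, and different $i$ give different double cosets. By Witt's theorem, $u\mapsto\beta'=p^ju^{-1}\beta$ identifies $S(\Q)\bs M(\Q)$ with the set of rational solutions of $Q(\beta')=mp^{2j}$. Since $N(\Q)$ is dense in $N(\A_f)$, two solutions give the same double coset exactly when they are related by the finite group $\Gamma_{i,\infty}/\Lambda_i$. The group $S(\Q)N(\A_f)\cap gK_fg^{-1}$ contains the closure of $\sn(p^ju\Lambda_i)$ with bounded index, so it has volume $\asymp p^{-jd}$. The double coset therefore has measure $\asymp p^{jd}$ in the quotient. By \eqref{eq:transform}, $p^{jd}|A(\beta,g)|^2=|A(\beta',g_i)|^2$. This proves \eqref{eq:adelic}.

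We can write $E_j=E^p\times\{\sh=j\}$, where $E^p\subset G(\A_f^p)$ does not depend on $j$. For $g^p\in E^p$, define a function on $G(\Q_p)$ with values in $L^2(S(\Q)\bs S(\A_f))$ by
\[
f_{g^p}(g)(s)=A(\beta,sg^pg).
\]
It is a right $K$-invariant eigenfunction of $\cH_p$. By \eqref{eq:transform} it satisfies \eqref{eq:bessel}, with $S(\Q_p)$ acting by right translation. The left side of \eqref{eq:adelic} is the integral of $\|f_{g^p}\one_{\sh=j}\|^2$ over $H(\A_f^p)\bs E^p$. It is finite for all $j$ and zero for $j<0$.

The space $L^2(S(\Q)\bs S(\A_f))$ is a Hilbert sum of irreducible representations of $S(\A_f)$, and hence also of $S(\Q_p)$. Apply Proposition \ref{prop:local} to each component of $f_{g^p}$, square, sum over the components, and integrate over $g^p$. The theorem follows from \eqref{eq:adelic}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
In this proof all constants depend only on $n$. Choose $x\in(\C^\times)^k$ such that $\sT(F)f=F(x)f$ for all symmetric $F$, and such that $\nu=(\log|x_1|,\dots,\log|x_k|)$ is dominant. Put $\sigma=\nu+J^{-1}\omega_k$ and $\Sigma=\Sigma(\sigma)$. We construct an amplifier $F=F_1F_2$.

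The first factor removes the spectrum outside $\Sigma$. Let
\[
F_1(z)=\prod_{i=1}^k\ \prod_{c}\ \prod_{\omega\in\cW\omega_i}\big(1-(z^\omega/c)^J\big),
\]
where $c$ runs over the roots of $R_i^>$ with multiplicity. This polynomial is symmetric and divisible by each $R_i^>(z^{\omega_i})$. It has $O(1)$ factors, so its exponents have size $O(J)$. We have $|z^\omega/c|\le1$ on $\Sigma$, and $|x^\omega/c|^J\le e^{-1}$. Therefore
\begin{equation}\label{eq:F1}
\sup_\Sigma|F_1|\ll1\ll|F_1(x)|.
\end{equation}

The second factor moves the support into the range of Lemma \ref{lem:vanishing}. Let $\lambda_0=C_1J\,(k,k-1,\dots,1)$, where $C_1$ is a large integer constant. Let $\lambda=l\lambda_0$, with $1\le l\le|\cW|$ to be chosen, and put
\[
F_2(z)=\sum_{w\in\cW}w\Big(z^\lambda\prod_\alpha(1-q_\alpha^{-1}z^{-\alpha})\Big).
\]
Expanding the product gives $O(1)$ monomials $z^{w(\lambda-\gamma)}$, where $\gamma$ is a sum of distinct positive coroots and $\lambda-\gamma$ is dominant. Their coefficients are $1$ for $\gamma=0$ and $O(1/p)$ otherwise. Since $(\sigma-\nu)\cdot\lambda\ll1$, it follows that
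\[
\sup_\Sigma|F_2|\ll e^{\sigma\cdot\lambda}\ll e^{\nu\cdot\lambda},\qquad e^{-\nu\cdot\lambda}F_2(x)=\sum_{w\in\cW}\zeta_w^{\,l}+O(1/p),
\]
where $\zeta_w=e^{-\nu\cdot\lambda_0}x^{w\lambda_0}$. We have $\max_w|\zeta_w|=1$. By Newton's identities, the first $|\cW|$ power sums of such a tuple cannot all vanish. By compactness, one of them has modulus $\gg1$. Choose $l$ accordingly. For $p_0$ large enough we obtain
\begin{equation}\label{eq:F2}
\sup_\Sigma|F_2|\ll e^{\nu\cdot\lambda}\ll|F_2(x)|.
\end{equation}
By \eqref{eq:F1}, \eqref{eq:F2}, and Lemma \ref{lem:norm}, we have $F(x)\ne0$, and the norm of $\sT(F)$ on $\cV^K$ is $O(|F(x)|)$.

As $F_1$ is symmetric, (H1) shows that $\sT(F)$ is a linear combination of the functions $\one_{C_{\lambda'}}$, where $\lambda'$ runs over the exponents of $F_1(z)z^\lambda\prod_\alpha(1-z^{-\alpha})$. These exponents lie within $O(J)$ of $\lambda$, with a constant independent of $C_1$. If $C_1$ is large they are therefore dominant, as (H1) requires, and satisfy
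\[
2J+4\le\lambda'_k\le\lambda_1'\le C_2J
\]
for some constant $C_2$.

Let $f_1=f\one_{\sh\le J}$ and $f_2=f\one_{J<\sh\le(C_2+1)J}$. Since $\sh(gg')\le\sh(g)+\lambda_1'$ for $g'\in C_{\lambda'}$, the functions $\sT(F)f$ and $\sT(F)(f_1+f_2)$ agree on $\{\sh\le J\}$. By Lemma \ref{lem:vanishing}, $\langle\sT(F)f_1,f_1\rangle=0$. Hence
\[
|F(x)|\,\|f_1\|^2=|\langle\sT(F)f_2,f_1\rangle|\ll|F(x)|\,\|f_2\|\,\|f_1\|,
\]
and so $\|f_1\|\ll\|f_2\|$.
\end{proof}

\end{document}
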